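# Bipartite degree realization is NP-intermediate unless NP has subexponential algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deciding whether a list of $n$ integers is the degree sequence of a bipartite graph is a problem going back to Rao (1981). It has been open whether it is in P or NP-complete. We solve it in time $2^{2^{O(\sqrt{\log n})}}$, and we prove that it is NP-hard under reductions with the same running time. Hence it is neither in P nor NP-complete, unless every problem in NP can be solved in time $2^{n^{o(1)}}$.

## 1. Introduction

*Bipartite Degree Realization* (BDR) asks whether a list of $n$ positive integers is the degree sequence of a simple bipartite graph. The two sides are not given. When they are given, the answer is classical.

**Gale–Ryser theorem** [5, 8]. *Multisets $A,B$ of nonnegative integers with equal sums are the degrees of the two sides of a simple bipartite graph if and only if, for every $k$, the $k$ largest elements of $A$ sum to at most $\sum_{b\in B}\min(b,k)$.*

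Rao [7] listed the characterization of bipartite degree sequences as an open problem. The best previous results are as follows.

- Bar-Noy, Böhnlein, Peleg and Rawitz [2] solved BDR for lists with a well-behaved partition into high and low degrees.
- The same authors [3] showed that the multigraph version is NP-hard. That result uses exponentially large degrees and does not apply to simple graphs.
- Miklós [6] gave a polynomial algorithm when all degrees lie in $[\alpha n,\beta n]$ with $\alpha(1-\beta)\ge\beta^2$. He also showed that certain restricted versions are NP-complete if BDR is.
- Wang [10] gave a practical algorithm and asked about $c$-colourable realizations. In [11] he suggested that the existence of a triangle-free realization may be NP-intermediate.

To my knowledge, no subexponential algorithm and no hardness result was known for BDR. The planar analogue was recently shown to be NP-complete [12]. The bipartite problem behaves differently.

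**Theorem 1.** *BDR can be solved deterministically in time $2^{2^{O(\sqrt{\log n})}}$.*

**Theorem 2.** *There is a deterministic many-one reduction from 3-SAT to BDR that runs in time $2^{2^{O(\sqrt{\log N})}}$ on formulas of size $N$. Every entry of an output list exceeds $2/5$ of the length of the list.*

Both theorems are unconditional. Let $\mathcal F$ be the class of functions $2^{2^{O(\sqrt{\log n})}}$. Each of them is at most $2^{n^{o(1)}}$.

**Corollary 3.** *Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(\mathcal F)$:*

1. *BDR is not NP-hard under polynomial-time reductions.*
2. *BDR has no polynomial-time, or even quasi-polynomial-time, algorithm.*
3. *Statement 2 also holds for the existence of a triangle-free realization, and of a $c$-colourable realization for each fixed $c\ge2$.*

*Moreover, unless $\mathrm{coNP}\subseteq\mathrm{NTIME}(\mathcal F)$, BDR is not in coNP, so it has no good characterization in the sense of Edmonds.*

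*Proof.* The class $\mathcal F$ is closed under polynomial changes of the argument and quasi-polynomial changes of the value. This gives statements 1 and 2 and the last sentence. A triangle-free graph of order $n$ and minimum degree above $2n/5$ is bipartite [1]. Adding $c-2$ dominating vertices turns 2-colourability into $c$-colourability. These two facts give statement 3. ∎

Some hypothesis is needed, since BDR is in NP. Ours is much weaker than the Exponential Time Hypothesis: a $2^{N/\mathrm{polylog}\,N}$ algorithm for 3-SAT would not contradict it. We do not determine the exact running time of BDR.

**Method.** We start from the idea used by Barrus, Trenk and Whitman [4], following Tyshkevich [9]. Equality in a Gale–Ryser inequality decomposes every realization into components, and a non-rigid graph can be placed inside a host that is determined by its degrees. Miklós [6] also uses such an equality, for padding.

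When the sides are unknown, one degree value can occur in two components, once on each side, so the components interact. Theorem 1 shows that an extremal solution has a narrow pattern of interactions. Theorem 2 builds a rigid host in which the pattern is wide enough to compute.

Throughout, $x_+=\max(x,0)$ and logarithms are binary.

## 2. Proof of Theorem 1

Assume that the entries lie in $[1,n-1]$ and have sum $2m$. Consider partitions $(A,B)$ of the list into multisets of sum $m$. Such a partition is *feasible* if it satisfies the Gale–Ryser inequalities. Put

$$f_A(t)=\sum_{a\in A}(a-t)_+,\qquad \alpha(t)=|\{a\in A:a\ge t\}|,\qquad \beta(k)=|\{b\in B:b>k\}|,$$

define $f_B$ likewise, and let

$$\Gamma(k,t)=f_A(t)+f_B(k)+kt-m$$

for integers $0\le k,t\le n$. Then

$$\Gamma(k,t)-\Gamma(k,t-1)=k-\alpha(t),\qquad \Gamma(k+1,t)-\Gamma(k,t)=t-\beta(k).\tag{1}$$

So $\Gamma$ is convex in each variable.

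The minimum of $f_A(t)+kt$ is the sum of the $k$ largest elements of $A$. It is attained at the next largest element $a_{k+1}$, taken to be $0$ if there is none. Thus $(A,B)$ is feasible exactly when
$$\sigma(k):=-\min_t\Gamma(k,t)\ge0\quad\text{for all }k.$$
By symmetry, feasibility also gives $\min_k\Gamma(k,t)\le0$ for all $t$.

In Sections 2.1–2.3, fix a feasible partition that **maximizes $\sum_k\sigma(k)$**.

### 2.1 A staircase certificate

By (1), $t$ minimizes $\Gamma(\alpha(t),\cdot)$ and $k$ minimizes $\Gamma(\cdot,\beta(k))$. Hence $\Gamma(\alpha(t),t)\le0$ and $\Gamma(k,\beta(k))\le0$.

Set $k_0=0$. Let $t_j$ be the least $t$ with $\Gamma(k_j,t)\le0$, and let $k_{j+1}$ be the greatest $k$ with $\Gamma(k,t_j)\le0$. If $t_j\ge1$, these choices and (1) give

$$k_j<\alpha(t_j)\le k_{j+1},\qquad t_{j+1}\le\beta(k_{j+1})<t_j\le\beta(k_j).\tag{2}$$

Stop when $t_r=0$. Then $k_{r+1}=n$. By convexity, the inequalities $\Gamma(k_j,t_j)\le0$ and $\Gamma(k_{j+1},t_j)\le0$ certify feasibility.

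Choose a decreasing bijection $T:\mathbb R\to\mathbb R$ with $Tt_j=k_j$ for $0\le j\le r$, and let $c$ be its fixed point. Call an interval *rich* if it contains two of the points $t_j$. If $[u,v]$ is rich, then (2) gives

$$\alpha(v)\le Tu,\qquad \alpha(u)\ge Tv,\qquad \beta(Tu)\le v,\qquad \beta(Tv)\ge u.\tag{3}$$

**Lemma 4.** *Let $I$ be the union of consecutive closed intervals $I_1,I_2,I_3$, where $I_1$ and $I_3$ are rich. Then $A$ has at least $|TI_2|$ elements in $I$, and $B$ has at least $|I_2|$ elements in $TI$. Here $|\cdot|$ denotes length.*

*Proof.* Let the endpoints be $u_0<u_1<u_2<u_3$. By (3), $\alpha(u_0)-\alpha(u_3)\ge Tu_1-Tu_2$ and $\beta(Tu_3)-\beta(Tu_0)\ge u_2-u_1$. ∎

### 2.2 Exchanges

**Lemma 5.** *Let $[p,p']$ and $[q,q']$ be disjoint intervals with $p>0$, $\alpha(p)\le q$ and $\alpha(q')\ge p'$. Take a nonempty family of disjoint pairs $(a,b)\in A\times B$ with $p\le b<a\le p'$, and another with $q\le a<b\le q'$. Then the two families have different values of $\sum|a-b|$.*

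*Proof.* Suppose both sums equal $\delta$, and exchange the members of every pair. Both sides still have sum $m$. Define
$$u(z)=\sum_{\text{first family}}\bigl(\min(a,z)-\min(b,z)\bigr),\qquad v(z)=\sum_{\text{second family}}\bigl((b-z)_+-(a-z)_+\bigr).$$
The function $u$ rises from $0$ to $\delta$ on $[p,p']$, and $v$ falls from $\delta$ to $0$ on $[q,q']$. The exchange decreases $\Gamma(k,t)$ by
$$\bigl(v(k)-u(t)\bigr)+\bigl(u(k)-v(t)\bigr).$$

Take $t=a_{k+1}$. If $u(t)>0$, then $k<\alpha(p)\le q$, so $v(k)=\delta$. If $v(t)>0$, then $k\ge\alpha(q')\ge p'$, so $u(k)=\delta$. Both brackets are therefore nonnegative, and no $\sigma(k)$ decreases. For $k=\alpha(p)$ the first bracket equals $\delta$. This contradicts maximality. ∎

The next lemma is folklore.

**Lemma 6.** *Any $p$ integers in $[1,q]$ and any $q$ integers in $[1,p]$ have nonempty subfamilies with equal sums.*

*Proof.* Let $X_i$ and $Y_j$ be the partial sums. By symmetry assume $X_p\le Y_q$. For $0\le i\le p$, take the least $j$ with $Y_j\ge X_i$. Then $Y_j-X_i\in[0,p-1]$, so two of these differences coincide. ∎

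Put
$$D=\lceil\sqrt{\log n}\,\rceil,\quad R=4^D,\quad H=2D+2,\quad K=2+7^D(4R+1)H(1+\lfloor\log n\rfloor)^2.$$

**Lemma 7.** *Suppose $T^2y\ne y$, and let $J$ be the interval between $y$ and $T^2y$. Then $J$ can be cut into at most $K$ open intervals $P$ such that, for each $P$, some $T^iP$ with $0\le i<H$ is not rich.*

*Proof.* Order $J$ from $y$ to $T^2y$. Call a closed interval $I\subseteq J$ a *track* if $T^iI$ is rich for all $0\le i<H$. Starting at $y$, repeatedly cut off the shortest possible track. The interior of each such track has the required property, as does the interior of the final remainder. It suffices to show that we cannot obtain $K$ tracks.

Suppose we can. Set aside the first and the last, and divide the others into groups of $7^D$ consecutive tracks. Regard each group as the root of a 7-ary tree of intervals whose leaves are tracks. For a node $I$, write $s_i(I)=|T^iI|$. The interval $T^iI$ is rich and lies between two rich intervals, so $1\le s_i(I)\le n$ for $0\le i<H$.

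In each tree, start at the root with $i=D$. Move from $(I,i)$ to $(I',i')$ whenever $I'$ is a child of $I$, $|i'-i|\le1$, and
$$s_{i'}(I')\,s_{i'+1}(I')<s_i(I)\,s_{i+1}(I)/R.$$
Since $R^D\ge n^2$, there are at most $D-1$ moves. We stop at a non-leaf $I$ with $1\le i\le2D-1$. Every child $I'$ then satisfies
$$s_{i-1}(I'),\ s_{i+1}(I')\ge s_{i+1}(I)/R,\qquad s_i(I'),\ s_{i+2}(I')\ge s_i(I)/R.$$

Apply Lemma 4 to images of the first three children to find elements of $B$. Apply it to images of the last three to find elements of $A$. We obtain:

- at least $s_{i+1}(I)/R$ disjoint pairs $(a,b)$ in $T^iI$;
- at least $s_i(I)/R$ disjoint pairs $(a,b)$ in $T^{i+1}I$.

In every pair, $b$ strictly precedes $a$ in the order inherited from $J$.

By the choice of $K$, some $4R+1$ stopping nodes share the same $i$ and the same powers of two $g,w$ with $g\le s_i(I)<2g$ and $w\le s_{i+1}(I)<2w$. The last $2R$ of these nodes supply $2w$ pairs in $T^iJ$ with differences at most $2g$. The first $2R$ supply $2g$ pairs in $T^{i+1}J$ with differences at most $2w$. By Lemma 6, nonempty subfamilies have equal total difference.

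It remains to check the hypotheses of Lemma 5. The intervals $T^iJ$ and $T^{i+1}J$ lie on opposite sides of $c$. Let the first $2R$ nodes extend from $e_1$ to $e_2$, and the last $2R$ from $e_3$ to $e_4$. Put $X_j=T^ie_j$ and $Y=T^iy$. The interval between $X_2$ and $X_3$ is rich, and so is the interval between $TY$ and $TX_1$.

- If $X_1<X_4$, take $[p,p']=[X_3,X_4]$ and $[q,q']=[TX_2,TX_1]$. By (3), $\alpha(p)\le q$ and $\alpha(q')\ge T^2Y\ge p'$.
- If $X_1>X_4$, take $[p,p']=[TX_1,TX_2]$ and $[q,q']=[X_4,X_3]$. By (3), $\alpha(q')\ge p'$ and $\alpha(p)\le T^2Y\le q$.

In both cases $p$ is the upper end of a rich interval, so $p>0$. This contradicts Lemma 5. ∎

### 2.3 A narrow ordering

Call the numbers $k_j$ and $t_j$ *marks*. Form a graph on the marks by joining numerically consecutive marks, and by joining $t_j$ to $k_j=Tt_j$.

**Lemma 8.** *The marks can be ordered so that $O(KH\log n)$ edges leave each initial segment.*

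*Proof.* Let $U$ be a set of at least two marks. We partition $\mathbb R$ into classes, each containing at most half of $U$, with $O(KH)$ edges between different classes. Ordering the classes one after another and recursing then proves the lemma.

The intervals $[Tx,x]$ with $x\ge c$ are nested and exhaust $\mathbb R$. Choose $x$ so that the interior and the exterior of $[Tx,x]$ each contain at most half of $U$. If $T^2x=x$, then $T$ preserves the interior and the exterior. These two sets and the individual endpoints are suitable classes.

Otherwise let $J$ be the closed interval between $x$ and $T^2x$. The intervals $T^iJ$, $i\in\mathbb Z$, have disjoint interiors. Apply Lemma 7 to $J$ and to $T^{-H}J$, and take the common refinement in $J$. This gives $O(K)$ open pieces $P$. Each has indices $-H\le i(P)<0\le j(P)<H$ such that $T^{i(P)}P$ and $T^{j(P)}P$ are not rich. After one more cut, at a median, each set $\bigcup_{|i|\le H}T^iP$ contains at most half of $U$.

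Let $Z$ consist of the images of the endpoints of the pieces under $T^i$, $|i|\le H$. Use the following classes:

- the individual points of $Z$;
- for each piece $P$, the set $C_P=\bigcup_{i(P)<i\le j(P)}T^iP$;
- the rest of the interior of $[Tx,x]$;
- the rest of its exterior.

Consecutive marks in different classes have a point of $Z$ weakly between them. There are $O(KH)$ such edges, and $O(KH)$ edges with an end in $Z$.

An edge from $t$ to $Tt$ that enters or leaves $C_P$ has $t\in T^{i(P)}P\cup T^{j(P)}P$. There are at most two such edges for each $P$. Finally, if $t$ and $Tt$ lie on different sides of the boundary of $[Tx,x]$, then $Tt\in J\subseteq Z\cup\bigcup_PC_P$. So no such edge joins the last two classes. ∎

### 2.4 The algorithm

Consider the following nondeterministic procedure. It stores two initially empty unions of intervals $X,Y\subseteq[0,n]$ and a set of *active* integers. For each active $z$ it stores guesses for $\alpha(z)$ and $f_A(z)$, which also determine $f_B(z)$. It has four moves.

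1. Activate an integer that is neither active nor in $X$, and guess its values. We require $f_A(0)=m$ and $\alpha(n)=f_A(n)=0$.
2. Take active $z<z'$ such that $(z,z')$ avoids $X$ and all active points. The guesses prescribe the number and the sum of the elements of $A$ in $[z,z')$. If the input has such a submultiset in $[z,z')$, add $[z,z']$ to $X$. This subset-sum test takes polynomial time.
3. If $k,k',t$ are active and the guesses give $\Gamma(k,t)\le0$ and $\Gamma(k',t)\le0$, add $[k,k']$ to $Y$.
4. Forget an active point in the interior of $X$ relative to $[0,n]$.

The procedure accepts when $X=Y=[0,n]$.

In an accepting run, no point is activated twice, and the intervals from move 2 tile $[0,n]$. Their submultisets combine into a multiset $A$ that agrees with all guesses. By move 3 and convexity, the resulting partition is feasible.

Conversely, suppose a feasible partition exists. Activate the marks of the extremal partition in the order of Lemma 8. Test consecutive marks and triples $(k_j,k_{j+1},t_j)$ as soon as possible, and forget each mark after its last test.

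For a partly activated triple, either the edge $t_jk_j$ or an edge between consecutive marks in $[k_j,k_{j+1}]$ leaves the current initial segment. So only $O(KH\log n)$ points are active at a time. The endpoints of the components of $X$ and $Y$, other than $0$ and $n$, are active.

It therefore suffices to search a graph of $n^{O(KH\log n)}=2^{2^{O(\sqrt{\log n})}}$ states. This proves Theorem 1. ∎

## 3. Proof of Theorem 2

The notation of Section 2 is not used here.

The vertices of our instance lie in layers. Each inner layer checks one equation, using one pair of vertices for each variable. The degrees force all other vertices onto prescribed sides. Nearly tight Gale–Ryser inequalities between consecutive layers then force all layers to use the same assignment.

### 3.1 The source problem

Represent truth values by $\pm1$. Replace each clause $l_1\vee l_2\vee l_3$ by
$$l_1+l_2+l_3-z_0+z+z'=0,$$
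where $z_0$ is a global variable and $z,z'$ are new. By symmetry we may take $z_0=1$. The equation is then solvable exactly when the clause holds.

Let $k\ge2$ be least with $2^{k^2}\ge N+2$. Put $r=2^k$ and $L=2r^k$. Number the variables $1,5,9,\dots$, and add unused variables and trivial equations. We obtain a system

$$\sum_{i=1}^K a_{\ell i}x_i=0\quad(2\le\ell\le L-1),\qquad x\in\{\pm1\}^K,\tag{4}$$

where $K=2^h\ge4$, $\sum_i|a_{\ell i}|\le6$, and $K,L\le N^{O(1)}$.

If (4) is solvable, it has a solution with $\sum x_i=\sum ix_i=0$: fill each block of four variables as $(x,-x,-x,x)$. Put $u_{\ell i}=20+a_{\ell i}$ and $\varepsilon_\ell=(-1)^\ell$.

### 3.2 The construction

There are layers $V_1,\dots,V_L$. Layer $\ell$ has a *width* $M_\ell$, and each of its vertices has an integer *position* $\pi(v)\in[0,M_\ell]$. Positions will determine degrees. The vertices are of three sorts:

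- *forward vertices* and *left pads*, intended for side $A$;
- *backward vertices*, *right pads* and *sentinels*, intended for side $B$;
- *pairs* $v^-_{\ell i},v^+_{\ell i}$, for $2\le\ell\le L-1$ and $1\le i\le K$.

In counts and sums over forward or backward vertices, a pair counts as one forward and one backward vertex, both at its mean position.

Given a partition $(A,B)$ of the vertices, let $\Delta(v)$ be $1_A(v)-1$, $1_A(v)$ or $1_A(v)-\frac12$ for the three sorts respectively. A vertex of the first two sorts is *misplaced* if $\Delta(v)\ne0$. Put
$$p_{\ell i}=\Delta(v^-_{\ell i})+\Delta(v^+_{\ell i}),\qquad x_{\ell i}=\Delta(v^-_{\ell i})-\Delta(v^+_{\ell i}).$$
These numbers lie in $\{0,\pm1\}$, and exactly one of them is nonzero.

Each interval $[0,M_\ell]$ will be divided into *cells*: a left shield, the cells of a core, and a right shield. The following rule fixes the numbers of vertices.

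> In each cell, $V_\ell$ has as many forward vertices as the length of that cell in layer $\ell+1$, and as many backward vertices as its length in layer $\ell-1$. A missing layer gives zero.

All these vertices will lie in the middle fifth of their cell.

**A checksum.** The core cells correspond to the nodes of a complete binary tree of height $h$, with leaves $1,\dots,K$ from left to right. Let $s_j(i)$ be $-1$ or $1$ according as leaf $i$ lies to the left or right of its ancestor of height $j$. For each $\ell<L$, each non-leaf core cell has one distinguished forward vertex, called a *single*. Consider these integer-valued linear forms in $\Delta$:

- (C1) $\sum_{v\text{ single}}\Delta(v)$;
- (C2) $\sum_{\ell,i}\ell p_{\ell i}$, and for $1\le j\le h$ both $\sum_{\ell,i}s_j(i)p_{\ell i}$ and $\sum_{\ell,i}\varepsilon_\ell s_j(i)p_{\ell i}$;
- (C3) $\sum_i i\,(x_{L-1,i}-x_{2,i})$;
- (C4) $\sum_{\ell,i}u_{\ell i}x_{\ell i}$.

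List them in this order as $\Lambda_0,\Lambda_1,\dots$, and define integers $\kappa(v)$ by
$$\Lambda=\sum_t(LK)^{2t}\Lambda_t=\sum_v\kappa(v)\Delta(v).$$
Every form but the last has absolute value below $(LK)^2$. So $\Lambda=0$ forces all of them to vanish. Set
$$U=10\sum_v|\kappa(v)|,\qquad P=100LKU,\qquad R=100L,\qquad \lambda=100LKRP.$$

**The core.** Let $\delta_{-1}=0$, $\delta_0=1$ and $\delta_{j+1}=\lambda\delta_j-\delta_{j-1}$. Put
$$e_j=P\delta_j,\qquad S_j=e_0+\dots+e_j,\qquad S_{-1}=0,\qquad w=RS_h,\qquad y=20w^{10}+w.$$
Note that $2S_{j-1}<e_j$.

The core is $[20w^{10},y]$, and $o$ denotes its midpoint. Divide it recursively. An interval of length $RS_j$ consists of a central cell of *height* $j$ and length $\mu_j=R(e_j-S_{j-1})$, flanked by two intervals of length $RS_{j-1}$. A cell of height $j$ thus has midpoint $o+\frac R2\sum_{t>j}\pm e_t$. In particular, leaf $i$ has midpoint
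$$m_i=o+\tfrac R2\sum_{j=1}^h s_j(i)e_j.$$

Place $v^\pm_{\ell i}$ at $m_i\pm Uu_{\ell i}+\varepsilon_\ell\kappa(v^\pm_{\ell i})$. The mean of these two positions is an integer. In layers $1$ and $L$, use instead one forward, respectively backward, vertex at $m_i$.

Every other vertex of $V_\ell$ in a cell of height $j$ with midpoint $m$ has position

$$m+\varepsilon_\ell\bigl(2\ell S_j+c(v)e_j+\kappa(v)\bigr).\tag{5}$$

Those that are not singles are called *bulk* vertices. They have $\kappa=0$. Backward bulk vertices have $c=-1$, and forward bulk vertices in leaves have $c=1$.

For $j\ge1$, write $2\mu_jS_{j-1}=qe_j+q'$ with $0\le q'<e_j$. Then $q<\mu_j$ and $P\mid q'$. Give $c=2$ to $q$ forward bulk vertices, $c=1$ to the other forward bulk vertices, and $c=1+q'/e_j$ to the single. The average of $c(v)e_j$ over these forward vertices is $e_j+2S_{j-1}$.

Every core vertex lies within $(4L+3)e_j\le\mu_j/10$ of the midpoint of its cell.

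**The left shield** is $[0,20w^{10}]$. Let $c_1=c_{L-1}=P$, and let $c_\ell=20U$ otherwise. The forward vertices of $V_\ell$ lie at $9w^{10}$, except for one at $9w^{10}+c_\ell$. The backward vertices lie at $11w^{10}+\varepsilon_\ell w^4$, except for $20w^7$ of them at $11w^{10}+\varepsilon_\ell(w^4-w^7)$. Their mean position is $11w^{10}$.

Call an endpoint of a core cell a *cut point*. For a cut point $z$ and $\ell<L$, put
$$\sigma_\ell(z)=\sum_{\substack{v\in V_\ell\text{ forward}\\ \pi(v)<z}}\pi(v)+\sum_{\substack{v\in V_{\ell+1}\text{ backward}\\ \pi(v)<z}}\pi(v)-z^2.$$
This is the total displacement of these vertices from the midpoints of their cells. Ignoring $\kappa$, the vertices (5) of a cell have mean displacement $\varepsilon_\ell(2(\ell+1)S_j-e_j)$ in the first sum, and the opposite in the second. Hence

$$|\sigma_\ell(z)-c_\ell|\le U/10.\tag{6}$$

**Widths.** For $0\le\nu<r^k$, *unit* $\nu$ consists of layers $2\nu+1$ and $2\nu+2$. If $\nu>0$, let its last nonzero base-$r$ digit be $t$, in the place $r^j$. The unit and its layers then have *level* $j$ and *rank* $jr+t$. Unit $0$ has level $k$. Its layers $1$ and $2$ have ranks $kr+1$ and $kr$.

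Put
$$Q_k=20y^{10}+1,\qquad Q_{j-1}=Q_j^{10},\qquad W_j=20y^{10}Q_j.$$
Then $Q_j\equiv1\pmod{y^7}$ and $Q_{j-1}>W_j^5$. A layer of level $j$ has width $W_j$, so $W_0$ is the largest width.

**Pads and sentinels.** Layer $\ell$ has $n_\ell$ left pads at $0$ and $n_\ell$ right pads at $M_\ell$, with $n_\ell$ chosen below. Layer $L$ has $M_L$ additional right pads.

If unit $\nu$ has level $j\ge1$, then unit $\nu+1$ has level $0$. In its first layer, replace $2W_j$ right pads by *sentinels of type $j$*, at position $W_0-W_j^3$.

**The right shield** is $[y,M_\ell]$. For $\ell<L$, write $M=M_\ell=20y^{10}Q$ and $M'=M_{\ell+1}$.

Of the $M-y$ backward vertices of $V_{\ell+1}$, put $55y$ at $0.56M'$ and the rest at $0.55M'$. Their positions sum to $0.55MM'$.

Let $Z$ be the sum of $M'-\pi(v)$ over the sentinels of $V_{\ell+1}$. Either $Z=0$ or $Z=2M^4<M'$. Place the $M'-y$ forward vertices of $V_\ell$ at points $Qa$, where the integers $a\in[8.8y^{10},9.2y^{10}]$ satisfy:

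- $\sum Qa=0.45MM'+Z$;
- $\varepsilon_\ell a\equiv y^4\pmod{y^7}$, except for one vertex, the *anchor*, which has $\varepsilon_\ell a\equiv y^4+y^5$.

Such integers exist. The required mean of $a$ lies in $[9y^{10},9.1y^{10}]$, and both the required sum and the sum of the residues are divisible by $y^7$.

Finally, lower the position of the anchor by $y^2+\sigma_\ell(y)\le2y^2$. This gives

$$\sum_{v\in V_\ell\text{ forward}}\pi(v)=\sum_{v\in V_{\ell+1}\text{ backward or sentinel}}\bigl(M_{\ell+1}-\pi(v)\bigr).\tag{7}$$

**Degrees.** Write $j\sim\ell$ if $\min(j,\ell)$ is odd. Let $D_\ell=\frac12\sum_{j\sim\ell}|V_j|$, noting that every $|V_j|$ is even. The degree of $v\in V_\ell$ is

$$d(v)=D_\ell+\varepsilon_\ell\bigl(\pi(v)-M_\ell/2\bigr).\tag{8}$$

Choose $n_\ell$ with $0\le n_\ell-W_0^{3\,\mathrm{rank}(\ell)}<Q_0$ so that
$$D_\ell+M_\ell/2\equiv0\pmod{Q_0}\quad\text{for all }\ell.$$
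This is possible because the map from $(|V_\ell|/2)$ to $(D_\ell)$ is invertible over $\mathbb Z$. Indeed, $|V_1|/2=D_2$, $|V_L|/2=D_{L-1}-D_L$, and $|V_\ell|/2=\varepsilon_\ell(D_{\ell-1}-D_{\ell+1})$ otherwise.

**Size.** We have $\log U=O(\log^2N)$ and $\log y=O(\log^3N)$. The number $n$ of vertices therefore satisfies
$$\log n=O(kr\,10^k\log y)=2^{O(\sqrt{\log N})}.$$
The list can be written in time polynomial in $n$. Since $|V_1|>0.9n$, every degree is at least $|V_1|/2-W_0>2n/5$.

### 3.3 Surplus

For a partition $(A,B)$, write $A_\ell=A\cap V_\ell$ and $B_\ell=B\cap V_\ell$. Put
$$\xi_\ell=\tfrac12(|A_\ell|-|B_\ell|),\qquad g_\ell=\varepsilon_\ell\sum_{j\sim\ell}\xi_j\quad(0\le\ell\le L+1).$$
These are integers, and

$$g_0=0,\qquad g_{\ell+1}=g_{\ell-1}+\xi_\ell,\qquad g_{L+1}=-g_L.\tag{9}$$

The *host graph* $H$ joins $A_j$ completely to $B_\ell$ whenever $j\sim\ell$. Define the *surplus* of $v\in V_\ell$ as $s(v)=\varepsilon_\ell(d(v)-\deg_Hv)$, and extend $s$ additively to sets. By (8),

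$$s(v)=\pi(v)-M_\ell/2+g_\ell\ \ (v\in A_\ell),\qquad s(v)=\pi(v)-M_\ell/2-g_\ell\ \ (v\in B_\ell).\tag{10}$$

Call layer $\ell$ *correct* if $g_\ell=M_\ell/2$. In a correct layer, $s=\pi$ on $A_\ell$ and $s=\pi-M_\ell$ on $B_\ell$.

Suppose no vertex is misplaced and every pair is split. By (9) and the vertex counts, all layers are then correct. Two such partitions are obtained by putting all $v^-$, or all $v^+$, in $A$. Call their average the *reference*. Thus $\Delta$ measures the difference from the reference.

Since $H$ is bipartite, $d(A)-d(B)=\sum_\ell\varepsilon_\ell(s(A_\ell)-s(B_\ell))$. By (7), this vanishes for the reference. Consequently every partition with $d(A)=d(B)$ satisfies

$$\sum_v\Delta(v)d(v)=0.\tag{11}$$

Let $T_\ell=s(V_1\cup\dots\cup V_\ell)$, with $T_0=0$. By (9) and (10),
$$T_\ell-2g_\ell g_{\ell+1}=\sum_{j\le\ell}\ \sum_{v\in V_j}\bigl(\pi(v)-M_j/2\bigr),$$
which does not depend on the partition. For the reference, (7) shows that $T_\ell$ is the sum of the forward positions in $V_\ell$. There are $M_{\ell+1}$ of these if $\ell<L$, each below $M_\ell/2$, and none if $\ell=L$. So every partition satisfies

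$$T_\ell<2g_\ell g_{\ell+1}\quad(1\le\ell<L),\qquad T_L=M_L^2/2-2g_L^2.\tag{12}$$

Finally, put
$$\rho_\ell=-\sum_{v\in V_\ell}\Delta(v)\pi(v),\qquad \varphi_\ell(z)=\sum_{v\in V_\ell}\Delta(v)(z-\pi(v))_+.$$
If no vertex is misplaced, then at every cut point $z$,

$$\varphi_\ell(z)=\sum_{i:\,m_i<z}\bigl(p_{\ell i}(z-m_i)+Uu_{\ell i}x_{\ell i}\bigr)+\eta_\ell(z),\qquad \sum_\ell|\eta_\ell(z)|\le U/10.\tag{13}$$

The errors $\eta_\ell$ come from $\kappa$. The sum over $i$ is empty for $\ell\in\{1,L\}$.

### 3.4 A solution gives a realization

Take a solution of (4) with $\sum x_i=\sum ix_i=0$. Misplace no vertex, and split the pairs so that $x_{\ell i}=x_i$. Each layer contributes zero to each form (C1)–(C4). Hence $\rho_\ell=0$ for every $\ell$.

Fix $\ell<L$. We construct a bipartite graph $G_\ell$ between $A_\ell$ and $B_{\ell+1}$, with degrees $\pi(a)$ and $M_{\ell+1}-\pi(b)$ respectively. The pads are isolated and may be ignored. The two degree sums agree, by (7) and $\rho_\ell=\rho_{\ell+1}=0$.

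List the remaining $M_{\ell+1}$ vertices of $A_\ell$ as $a_1,a_2,\dots$ in increasing order of position. The Gale–Ryser inequality for the $M_{\ell+1}-z$ largest degrees reads
$$\tau(z):=\sum_{t\le z}\pi(a_t)-\sum_{b\in B_{\ell+1}}(z-\pi(b))_+\ge0.$$
We have $\tau(0)=\tau(M_{\ell+1})=0$.

At a cut point, $\tau(z)=\sigma_\ell(z)-\varphi_\ell(z)+\varphi_{\ell+1}(z)$. By (6) and (13), this is at least $20U-12U-U>0$ when $2\le\ell\le L-2$. For $\ell\in\{1,L-1\}$ it is at least $P-26KU-U>0$.

Now consider a cell with lengths $\mu$ in layer $\ell$ and $\mu'$ in layer $\ell+1$. Both are divisible by $5$. The increments of $\tau$ are
$$\tau(z+1)-\tau(z)=\pi(a_{z+1})-|\{b:\pi(b)\le z\}|.$$
By the middle-fifth property, the first $0.4\mu'$ increments in the cell are at least $0.4\mu$. The next $0.2\mu'$ are at least $-0.6\mu$, and the rest are negative. Sentinels affect only this last range. So $\tau$ is minimized at an endpoint of the cell, and $G_\ell$ exists.

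Delete the edges of $G_\ell$ from $H$ for odd $\ell$, and add them for even $\ell$. The result is a simple bipartite graph with degrees $\deg_Hv+\varepsilon_\ell s(v)=d(v)$.

### 3.5 A realization gives a solution

Let $(A,B)$ be the sides of a bipartite realization. Its two *strands* are $A_1\cup B_2\cup A_3\cup\cdots$ and $B_1\cup A_2\cup B_3\cup\cdots$.

**Lemma 9.** *Let $C_1\cup C_2\cup\cdots$ be a strand, with $C_j\subseteq V_j$. For $S\subseteq C_\ell$ and $S'\subseteq C_{\ell+1}$,*
$$s(C_1\cup\dots\cup C_{\ell-1}\cup S\cup S')+|S'|\,|C_\ell\setminus S|\ge0.$$

*Proof.* Let $X$ and $Y$ be the parts of the displayed union in odd and in even layers. They lie on opposite sides. Let $\bar X,\bar Y$ be their complements in those sides. In any bipartite graph on $(A,B)$,
$$\deg(X)-\deg(Y)=e(X,\bar Y)-e(\bar X,Y)\le|X||\bar Y|.$$
For $H$, the shortfall in this inequality counts the non-edges between $X$ and $\bar Y$ and the edges between $\bar X$ and $Y$. By the definition of $\sim$, each of these joins a vertex of $X\cup Y$ to an omitted vertex of the strand in an earlier layer. So the shortfall is at most $|S'||C_\ell\setminus S|$. The surplus $s(X\cup Y)$ is the value of $\deg(X)-\deg(Y)$ in $H$ minus its value in the realization. ∎

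Apply the lemma to both strands with $S'=\emptyset$. This gives the first inequality below, and taking complements in $V_\ell$ gives the second:

$$-T_{\ell-1}\le s(X)\le T_\ell\qquad\text{for all }X\subseteq V_\ell.\tag{14}$$

In particular $T_\ell\ge0$. By (12), the numbers $g_1,\dots,g_L$ are nonzero and have the same sign, and $|g_{L+1}|=|g_L|\le W_0$. Exchanging $A$ and $B$ if necessary, assume that $g_1,\dots,g_L$ are positive.

In the congruences below, the half-integer values of $\Delta$ cause no difficulty. We always remove the same multiple of the modulus from both members of a pair, and $p_{\ell i}$ is an integer.

#### Step 1: every layer is correct

**Claim A.** *If $|g_{\ell-1}|,|g_{\ell+1}|\le G$ and $n_\ell>4GW_0$, then layer $\ell$ is correct.*

We have $T_{\ell-1}\le2Gg_\ell$. If $g_\ell<M_\ell/2$, every left pad has surplus at most $-1$. Then (14) gives $n_\ell\le GW_0$, a contradiction.

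If $g_\ell>M_\ell/2$, every vertex of $B_\ell$ has surplus at most $M_\ell/2-g_\ell\le-g_\ell/W_0$. Then (14) gives $|B_\ell|\le2GW_0$. Hence
$$|V_\ell|=2|B_\ell|+2\xi_\ell\le4GW_0+4G<2n_\ell,$$
again a contradiction. This proves Claim A.

**Claim B.** *Let $1\le j\le k$, and suppose all layers of level at least $j$ are correct. If $\ell$ is the second layer of a unit of level $j$, then $g_{\ell+1}\le W_0$.*

Consider (11) modulo $Q_{j-1}$. By the choice of the $n_t$, we have $d\equiv-\pi$ in odd layers, and $d\equiv\pi-M_t$ in even layers $t$. We show that, apart from sentinels of type $j$, each layer contributes a residue of absolute value at most $W_j^2$.

Take first a unit of level at least $j$, with layers $t,t+1$. Then $T_t\le W_j^2$. By (14), both $\sum_{A_t}\pi$ and $\sum_{B_{t+1}}(M_{t+1}-\pi)$ lie in $[0,W_j^2]$. So do their reference values. Up to sign, the contributions of the two layers are the differences between these sums and their reference values.

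Now take a layer of level below $j$. Its width is divisible by $Q_{j-1}$. So are the positions of its pads, its sentinels of type below $j$, and its right-shield vertices, apart from the shift of the anchor. That shift, the left shield and the core contribute at most $4y^2$. Sentinels of type $j'>j$ contribute at most $2W_{j'}^4\le W_j$. The total is below $W_j^2$.

Each misplaced sentinel of type $j$ contributes $W_j^3$, and there are at most $LW_j$ of them. If there were any, the sum (11) would be congruent to a number strictly between $0$ and $W_j^5<Q_{j-1}$. So there are none, and $|B_{\ell+1}|\ge2W_j$.

If $g_{\ell+1}>W_0$, every vertex of $B_{\ell+1}$ has surplus below $-g_{\ell+1}/2$. Then $s(B_{\ell+1})<-W_jg_{\ell+1}<-T_\ell$, contrary to (14). This proves Claim B.

For a given layer $\ell$, call a number *bounded* if its absolute value is at most
$$G=W_0+2LW_0^{3(\mathrm{rank}(\ell)-1)}.$$
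Then $n_\ell>4GW_0$. Suppose we start from some $g_t$ with $|g_t|\le W_0$ and apply (9), using only values $\xi$ from layers of rank below $\mathrm{rank}(\ell)$. Every number obtained in this way is bounded.

For layer $1$, we have $g_0=0$, and $g_2$ is bounded, starting from $g_L$. So layer $1$ is correct by Claim A. For layer $2$, we now know $g_1$, and $g_3$ is bounded, starting from $g_{L+1}$. So layer $2$ is correct.

Treat the other units in decreasing order of rank. Let unit $\nu$ have layers $\ell,\ell+1$, level $j$ and last nonzero digit $t$. Put $\nu^-=\nu-tr^j$ and $\nu^+=\nu+r^j$. Every unit strictly between $\nu^-$ and $\nu^+$, other than $\nu$, has smaller rank than $\nu$.

The unit $\nu^-$ has level above $j$. If $a$ is its second layer, then $g_a\le W_0$ by correctness and $g_{a+1}\le W_0$ by Claim B. So $g_{\ell-1}$ and $g_\ell$ are bounded.

The unit $\nu^+$ has already been treated, unless $\nu^+=r^k$. In either case $|g_{2\nu^++1}|\le W_0$, so $g_{\ell+2}$ is bounded. Claim A now shows that layer $\ell+1$ is correct, and then that layer $\ell$ is correct. This completes Step 1.

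#### Consequences of Step 1

By (9), each $|A_\ell|$ has its reference value, so $\sum_{v\in V_\ell}\Delta(v)=0$. We may therefore measure positions from any origin when computing $\rho_\ell$. Also, (11) becomes

$$\sum_\ell\sum_{v\in V_\ell}\Delta(v)\,\varepsilon_\ell\,\pi(v)=0.\tag{15}$$

Let $E_\ell=s(B_\ell)+s(A_{\ell-1})+s(B_{\ell-2})+\cdots$, with $E_0=0$. Lemma 9 gives $E_\ell\ge0$. We have $E_1=\rho_1$, and by (7), $E_\ell-E_{\ell-2}=\rho_\ell-\rho_{\ell-1}$. Hence

$$\rho_\ell=E_\ell+E_{\ell-1}\ge0.\tag{16}$$

For a cut point $z$, let $f$ and $f'$ be the sums of $\Delta$ over the vertices before $z$ in $V_\ell$ and in $V_{\ell+1}$. Apply Lemma 9 to the parts $S\subseteq A_\ell$ and $S'\subseteq B_{\ell+1}$ lying before $z$. Since $|S'|=z-f'$ and $|A_\ell\setminus S|=M_{\ell+1}-z-f$, we get
$$E_{\ell-1}+\sum_S\pi+\sum_{S'}\pi-(z-f')(z+f)\ge0.$$
Substituting the definitions of $\sigma_\ell$ and $\varphi$, and using $E_{\ell-1}\le\rho_\ell$, gives

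$$\varphi_\ell(z)-\varphi_{\ell+1}(z)\le\rho_\ell+\sigma_\ell(z)+ff'.\tag{17}$$

#### Step 2: no vertex outside the core is misplaced

Write $\rho_\ell=\sum\Delta(v)(M_\ell/2-\pi(v))$. The left shield and the core have at most $2y$ vertices, which contribute at most $yM_\ell$. Every other misplaced vertex contributes at most $-M_\ell/25$. By (16), there are at most $25Ly\le y^2$ such vertices in all layers together.

Consider (15) modulo $y^7$. Pads, sentinels and backward right-shield vertices contribute $0$. The left shields and cores contribute less than $y^3$ in absolute value. A forward right-shield vertex has $\varepsilon_\ell\pi\equiv y^4$, except that an anchor has a residue in $[y^4,2y^5]$. If any of these vertices were misplaced, their residues would sum to a number in $[y^4,y^6+2Ly^5]$, contradicting (15). So none is misplaced.

Now write $\rho_\ell=-\sum\Delta(v)\pi(v)$. The left shield and the core contribute at most $2y^2$. A misplaced vertex beyond $y$ would contribute at most $-M_\ell/2$. By (16), there is none.

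The left shield is treated similarly. Measure positions from $10w^{10}$. The core contributes at most $22w^{11}$ to $\rho_\ell$, and every other misplaced vertex contributes at most $-w^{10}/2$. So there are at most $44Lw\le w^2$ such vertices in all.

Modulo $w^7$, each misplaced backward left-shield vertex contributes $w^4$ to (15). Everything else contributes less than $w^3$ in absolute value. So no such vertex is misplaced.

Finally, measure positions from $20w^{10}$. The core contributes at most $2w^2$ to $\rho_\ell$. A misplaced left pad or forward left-shield vertex would contribute at most $-10w^{10}$, so there is none.

In layers $1$ and $L$, all core vertices are intended for the same side. Since $\Delta$ sums to zero in each layer, these two layers have no misplaced vertex.

#### Step 3: no core vertex is misplaced

For a core vertex $v\in V_\ell$, put $\omega(v)=\varepsilon_\ell(\pi(v)-o)-2\ell S_h$. By (15) and Step 2,
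$$\sum_{v\text{ in the core}}\Delta(v)\omega(v)=0.$$
Modulo $U$, the left side equals $\Lambda$, and $|\Lambda|\le U/10$. So $\Lambda=0$, and all the forms (C1)–(C4) vanish.

By (C1), no single is misplaced. By (C2), the terms $p_{\ell i}(\varepsilon_\ell(m_i-o)-2\ell S_h)$ sum to zero. What remains is
$$\sum_{v\text{ bulk}}\Delta(v)\omega(v)=U\sum_{\ell,i}\varepsilon_\ell u_{\ell i}x_{\ell i}.$$
The left side is divisible by $P$, and the right side has absolute value below $P$. Both are therefore zero.

Let $\theta\in(0,2/\lambda)$ satisfy $\theta+1/\theta=\lambda$. The recurrence for $\delta_j$ gives
$$\theta\delta_j-\delta_{j-1}=\theta^{j+1},\qquad \theta^j\delta_j=1+\theta^2+\dots+\theta^{2j}<2.$$
By (5), a bulk vertex in a cell of height $j$ has
$$\omega(v)/P=c(v)\delta_j+\sum_{t>j}b_t\delta_t$$
with integers $|b_t|\le R$. Hence $\theta\omega(v)/P$ is congruent modulo $1$ to
$$\chi(v)=c(v)\theta^{j+1}+\sum_{t>j}b_t\theta^{t+1}.$$
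The last sum has absolute value below $\theta^{j+1}$. So $\chi(v)$ is positive for forward vertices, negative for backward vertices, and of absolute value below $3\theta^{j+1}$.

A cell of height $j$ has at most $2RP\delta_j$ bulk vertices in each layer, and there are fewer than $2K$ core cells. Thus $\sum|\chi(v)|<24LKRP\theta<1$. But $\sum\Delta(v)\chi(v)$ is an integer, and every misplaced bulk vertex makes a negative contribution to it. So none is misplaced.

#### Step 4: every pair is split

Formula (13) now applies. We have $\sum_ip_{\ell i}=0$ and $\rho_\ell=\varphi_\ell(y)$. Sum (13) at $z=y$ over $\ell$, and use (C2) and (C4). Together with (16), this gives

$$0\le\rho_\ell\le U/10\qquad\text{for all }\ell.\tag{18}$$

Put $p_{1i}=p_{Li}=0$. Suppose some $p_{\ell i}$ is nonzero, and take the least such $i$. Apply (17) at the right endpoint of leaf $i$, where $|ff'|\le1$. By (6), (13) and (18), every $\ell<L$ satisfies
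$$(p_{\ell i}-p_{\ell+1,i})\,RP/2\le52KU+P+U<2P.$$
Hence $0=p_{1i}\le p_{2i}\le\dots\le p_{Li}=0$, a contradiction. So all $p_{\ell i}$ vanish, and $x_{\ell i}\in\{\pm1\}$.

#### Step 5: the pairs encode a solution

By (13) and (18), $\sum_iu_{\ell i}x_{\ell i}=0$ for $2\le\ell\le L-1$. Since $u_{\ell i}=20+a_{\ell i}$ and $\sum_i|a_{\ell i}|\le6$, it follows that
$$\sum_ix_{\ell i}=0\qquad\text{and}\qquad\sum_ia_{\ell i}x_{\ell i}=0.$$
It remains to show that $x_{\ell i}$ does not depend on $\ell$.

Put $X_\ell(i)=\sum_{t\le i}x_{\ell t}$. For $2\le\ell\le L-2$, inequality (17) at the right endpoint of leaf $i$ gives
$$20U\bigl(X_\ell(i)-X_{\ell+1}(i)\bigr)\le12U+20U+U<40U.$$
The two partial sums have the same parity, so $X_\ell(i)\le X_{\ell+1}(i)$.

Finally, $\sum_iX_\ell(i)=-\sum_iix_{\ell i}$. By (C3), this takes the same value for $\ell=2$ and $\ell=L-1$. So all the inequalities $X_\ell(i)\le X_{\ell+1}(i)$ are equalities. Every inner layer carries the same sign vector, and this vector solves (4). This proves Theorem 2. ∎
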